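\documentclass{article}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\newtheorem*{mainthm}{\sc Theorem}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{defn}[thm]{\sc Definition}
\newtheorem{rem}[thm]{\sc Remark}

\title{Jacobians of automorphisms and exotic holomorphic\\ volume forms on $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\maketitle

\begin{abstract}
We show that for every $n\geq 2$ some zero-free entire functions on $\C^n$ are not Jacobians of holomorphic automorphisms, so that Moser's theorem has no holomorphic counterpart. In dimension two we determine all the Jacobians of finite order. We also construct a Fatou--Bieberbach domain into which no entire map has constant non-zero Jacobian.
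\end{abstract}

\section*{Introduction}

This paper deals with a basic question about the automorphism group of $\C^n$, $n\geq 2$: is every zero-free entire function the Jacobian of an automorphism? To put it in geometric terms, let
\[
\omega := dz_1\wedge \dots \wedge dz_n ,
\]
and denote by $J_F:=\det DF$ the Jacobian of a holomorphic map $F:\C^n\to\C^n$, so that $F^*\omega=J_F\,\omega$. The holomorphic volume forms on $\C^n$ are the forms $e^h\omega$ with $h$ entire. Two of them are {\em equivalent} if one is the pull-back of the other by a holomorphic automorphism, and those equivalent to $\omega$ are {\em standard}. Thus $e^h\omega$ is standard exactly when $e^h$ is the Jacobian of an automorphism, and we are asking whether all volume forms are standard. For $n=2$, this amounts to asking whether every holomorphic symplectic form on $\C^2$ has Darboux coordinates which map $\C^2$ biholomorphically onto itself.

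In the smooth category the problem is settled by the theorem of J.~Moser \cite{mos65} and its non-compact version \cite{gs79}: on $\R^m$, $m\geq 2$, total volume is the only invariant. Moser's proof integrates a time-dependent vector field. In the holomorphic category the vector field still exists, but it need not be complete.

On the other hand, the automorphism group of $\C^n$ is very large, by the work of J.-P.~Rosay and W.~Rudin \cite{rr88}, E.~Anders\'en \cite{and90}, and E.~Anders\'en and L.~Lempert \cite{al92} (see \cite{fk22} for a survey). If $h$ does not depend on $z_n$, then $e^h$ is the Jacobian of the triangular map $(z_1,\dots,z_{n-1},e^hz_n)$. Every finite jet of a local biholomorphism is the jet of an automorphism \cite{al92,for99}, so no obstruction can be read off a finite jet of $h$. The question has a bearing on the volume density property, which Anders\'en proved for $(\C^n,\omega)$ and D.~Varolin defined in general \cite{var01}: as F.~Kutzschebauch observes in \cite{kut14}, this property may depend on the choice of the volume form. For holomorphic contact structures on $\C^{2n+1}$, non-standard examples were found by F.~Forstneri\v{c} \cite{for18}. We have not found a non-standard volume form on $\C^n$, $n\geq 2$, in the literature.

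We answer the question in the negative in every dimension, and in dimension two we describe all the Jacobians of finite order. Recall that the zero-free entire functions of finite order are the functions $e^P$ with $P$ a polynomial. The statement involves the polynomials on $\C^2$
\begin{equation}
\label{normal}
R(z,w) = z^a \bigl(z^{\ell} w + p(z)\bigr)^b ,
\end{equation}
where $a,b$ are coprime positive integers, and either $\ell=0$ and $p=0$, or $\ell\geq 1$ and $p$ is a polynomial of degree less than $\ell$ with $p(0)\neq 0$.

\begin{mainthm}
\begin{enumerate}
\item Let $P$ be a polynomial on $\C^2$. Then $e^P$ is the Jacobian of a holomorphic automorphism if and only if, after a polynomial change of coordinates, $P$ is a polynomial in $z$, or a polynomial in some $R\neq zw$ of the form (\ref{normal}).
\item If $P,Q$ are polynomials on $\C^2$ and the forms $e^P\omega$, $e^Q\omega$ are equivalent but not standard, then they are equivalent by a polynomial automorphism.
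\item Let $n\geq 2$ and
\[
P_n(z) := (1-z_1-\dots-z_n)\, z_1^2\, z_2^3 \cdots z_n^{n+1}.
\]
The volume forms $e^{tP_n}\omega$, $t\in\C$, are pairwise inequivalent. For $t\neq 0$, the identity is the only automorphism of $\C^n$ which preserves $e^{tP_n}\omega$.
\item For every $n\geq 2$ there is a domain $\Omega\subset\C^n$, biholomorphic to $\C^n$, such that no holomorphic map $\C^n\to\Omega$ has constant non-zero Jacobian.
\end{enumerate}
\end{mainthm}

For instance, $e^{z^2w}$ and $e^{z(zw+1)}$ are Jacobians of automorphisms of $\C^2$, whereas $e^{zw}$ and $e^{z^2+w^3}$ are not. As a consequence we find that a volume form of finite order on $\C^2$ has the volume density property only when it is standard (Corollary \ref{vdp}). Statement (iv) shows that the restriction of $\omega$ itself to a Fatou--Bieberbach domain can be a non-standard form.

Here is an outline of the argument. An equivalence between $e^P\omega$ and $e^Q\omega$ is a solution $F$ of
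\begin{equation}
\label{moser}
J_F = e^{\,Q-P\circ F}.
\end{equation}
Nothing is known in advance about the growth of $F$. However, $J_F$ cannot grow much faster than $F$, so (\ref{moser}) forces $P\circ F$ to grow only about as fast as $\log |F|$. Whether this can happen depends on the fibres of $P$.

If the complement of finitely many fibres is of logarithmic general type, the second main theorem of value distribution theory bounds the growth of $F$ by that of $P\circ F$, and $F$ has to be polynomial. Comparing growth rates by Nevanlinna theory is a familiar way of restricting automorphisms, see e.g.\ \cite{nis84,and90,al92}. This argument gives (iii). In dimension two it leaves the polynomials whose generic fibres are unions of copies of $\C$ or of $\C^*$, and their normal forms are classical. All of them but one admit automorphisms which slide along the fibres and multiply the volume by a prescribed factor.

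The exception is $zw$. Value distribution theory alone cannot treat it, because (\ref{moser}) then has non-injective entire solutions with $Q=0$. We use injectivity as follows. If $F=(u,v)$ is injective, then $u$ is univalent and zero-free on every non-zero level curve of $uv$. Koebe's theorem, applied along the Hamiltonian flow of $uv$, bounds $J_F$ in terms of the product $uv$ alone, however large the two factors are. Such a bound is incompatible with $J_F=e^{-uv}$.

Finally, the domain in (iv) is the image of an infinite composition of automorphisms, each of which is triangular with respect to its own unitary basis. Changing the basis at each step lets us make the Jacobian very small along one of the unavoidable discrete sets of Rosay and Rudin.

\section{The growth of a zero-free Jacobian}

\paragraph{Notation.} We denote by $B_r$ the open Euclidean ball of radius $r$ about $0$ in $\C^n$. If $f$ is an entire function or map, we set $M(r,f):=\sup_{B_r}|f|$. A statement holds {\em for most $r$} if it holds for all $r\geq 2$ outside a set of finite Lebesgue measure. The letter $C$ stands for constants which do not depend on $r$.

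\paragraph{Three classical inequalities.} Borel's lemma \cite[Lemma 2.4]{hay64} says that every continuous non-decreasing function $\lambda:[1,\infty)\to[1,\infty)$ satisfies
\begin{equation}
\label{borel}
\lambda\Bigl(r+\frac{1}{\lambda(r)}\Bigr)\leq 2\lambda(r) \qquad \mbox{for most } r.
\end{equation}
If $h$ is entire, the Borel--Carath\'eodory inequality on the complex lines through $0$ gives
\begin{equation}
\label{bc}
M(r,h)\leq \frac{3r}{\delta}\Bigl(\log^+ M(r+\delta,e^h)+|h(0)|\Bigr), \qquad r\geq 1,\; 0<\delta\leq 1.
\end{equation}
Given an entire map $F:\C^n\to\C^n$, let
\[
T(r)=T(r,F):= 1+\int_{\partial B_r}\log\sqrt{1+|F|^2}\,d\sigma_r,
\]
where $\sigma_r$ is the rotation invariant probability measure. This function is continuous and non-decreasing. By Jensen's formula it is, up to an additive constant, the Nevanlinna characteristic of $F:\C^n\to\PP^n$ with respect to the hyperplane bundle. The integrand is subharmonic and non-negative, so the Poisson formula gives
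\begin{equation}
\label{poisson}
\log^+M(\rho-\delta,F)\leq 2\Bigl(\frac{\rho}{\delta}\Bigr)^{2n-1}T(\rho), \qquad 0<\delta<\rho.
\end{equation}
Taking $\delta=\rho/2$, we see that $F$ is polynomial as soon as $T(r)\leq C\log r$ for most $r$.

\begin{lem}
\label{small}
Let $F:\C^n\to\C^n$ be holomorphic, with $J_F=e^h$ for some entire function $h$. Then
\[
\log^+M(r,h)\leq C\log\bigl(rT(r)\bigr) \qquad \mbox{for most } r.
\]
\end{lem}

\begin{proof}
Set $\delta:=1/(3T(r))$. By (\ref{borel}), $T(r+3\delta)\leq 2T(r)$ for most $r$. For these $r$, inequality (\ref{poisson}) with $\rho=r+3\delta\leq 2r$ yields
\[
\log^+M(r+2\delta,F)\leq C\bigl(rT(r)\bigr)^{2n}.
\]
By the Cauchy estimate, $\|DF\|\leq M(r+2\delta,F)/\delta$ on $B_{r+\delta}$. Since $|J_F|\leq\|DF\|^n$, we get
\[
\log^+M(r+\delta,e^h)\leq C\bigl(rT(r)\bigr)^{2n}.
\]
Now (\ref{bc}) gives $M(r,h)\leq C(rT(r))^{2n+1}$.
\end{proof}

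\section{Polynomials of general type}

A smooth quasi-projective variety $Y$ can be written as $V\setminus D$, with $V$ a projective manifold and $D$ a reduced divisor with simple normal crossings. The logarithmic Kodaira dimension $\bar\kappa(Y)$ is the Iitaka dimension of $K_V+D$. It does not depend on $(V,D)$, and it does not decrease when $Y$ is replaced by a non-empty Zariski open subset (see \cite[Chapter 11]{iit82}).

\begin{defn}
A polynomial $P$ on $\C^n$ is of general type if there is a finite set $S\subset\C$ such that $\C^n\setminus P^{-1}(S)$ is non-empty and has logarithmic Kodaira dimension $n$.
\end{defn}

We need the equidimensional second main theorem of J.~Carlson and P.~Griffiths \cite{cg72}, in its version for big divisors and meromorphic maps (see \cite{sak74} and \cite[Chapter 3]{nw14}). Below, $T_f(r,A)$ is the characteristic of $f$ with respect to the line bundle $A$, and $N_1(r,Z)$ is the counting function of the divisor $Z$ with all multiplicities replaced by one.

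\begin{thm}
\label{smt}
Let $V$ be a projective manifold of dimension $n$, let $A$ be an ample line bundle on $V$, and let $D=\sum_i D_i$ be a reduced divisor with simple normal crossings such that $K_V+D$ is big. If $f$ is a meromorphic map from $\C^n$ to $V$ which has rank $n$ at some point, then
\[
T_f(r,A)\leq C\Bigl(\sum_i N_1(r,f^*D_i)+\log r\Bigr) \qquad\mbox{for most } r.
\]
\end{thm}

\begin{prop}
\label{general}
Let $P$ and $Q$ be polynomials on $\C^n$, with $P$ of general type. If the holomorphic map $F:\C^n\to\C^n$ satisfies $F^*(e^P\omega)=e^Q\omega$, then $F$ is polynomial, and both $J_F$ and $P\circ F-Q$ are constant.
\end{prop}

\begin{proof}
Set $h:=Q-P\circ F$, so that $J_F=e^h$. Let $S$ be as in the definition and $Y:=\C^n\setminus P^{-1}(S)$. Choose a compactification $(V,D)$ of $Y$ as above, together with a birational morphism $\pi:V\to\PP^n$ which is the identity on $Y$. Then $K_V+D$ is big, and $f:=\pi^{-1}\circ F$ is a meromorphic map of generic rank $n$.

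Outside the zero set of the entire function
\[
G:=\prod_{s\in S}(P\circ F-s)=\prod_{s\in S}(Q-h-s)\not\equiv 0,
\]
the map $f$ is holomorphic and takes values in $Y$. Hence each divisor $f^*D_i$ is supported in this zero set. By Jensen's formula and Lemma \ref{small},
\[
N_1(r,f^*D_i)\leq \log^+M(r,G)+C\leq C\log\bigl(rT(r)\bigr) \qquad\mbox{for most } r.
\]
Up to a bounded term, $T(r)$ equals $T_f(r,\pi^*\mathcal{O}(1))$, and this is at most $C(T_f(r,A)+1)$ when $A$ is ample. Therefore Theorem \ref{smt} gives $T(r)\leq C\log(rT(r))$, and hence $T(r)\leq C\log r$, for most $r$. So $F$ is polynomial. Its Jacobian is a polynomial without zeros, hence a constant, and $h$ is constant as well.
\end{proof}

\section{A distortion estimate}

In this section $n=2$ and the coordinates are called $(z,w)$. The next lemma takes the place of the second main theorem for the polynomial $zw$.

\begin{lem}
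\label{koebe}
Let $F=(u,v):\C^2\to\C^2$ be an injective holomorphic map. Then
\[
M(r,J_F)\leq \frac{8}{\delta^2}\,M(r+3\delta,uv), \qquad \forall\, r,\delta>0.
\]
\end{lem}

\begin{proof}
Set $g:=uv$ and $m:=M(r+3\delta,g)>0$, and consider the vector field
\[
X:=g_w\,\partial_z-g_z\,\partial_w .
\]
A direct computation gives
\begin{equation}
\label{ham}
Xg=0,\qquad Xu=u\,(u_zv_w-u_wv_z)=u\,J_F.
\end{equation}
By the Cauchy estimates, $|X|\leq m/\delta$ on $B_{r+2\delta}$ and $\|DX\|\leq m/\delta^2$ on $B_{r+\delta}$.

By continuity, it suffices to bound $|J_F(q)|$ at points $q\in B_r$ where $g(q)\neq 0$ and $J_F(q)\neq 0$. At such a point $X(q)\neq 0$, by (\ref{ham}). Set
\[
\tau:=\frac{\delta^2}{2m},\qquad \Delta:=\{t\in\C \mid |t|<\tau\}.
\]
Since $\tau m/\delta<\delta$, the solution of $\gamma'=X(\gamma)$, $\gamma(0)=q$, is defined on $\Delta$ and stays in $B_{r+\delta}$. It satisfies $\gamma''=DX(\gamma)\gamma'$, so Gronwall's inequality along the radii of $\Delta$ gives
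\[
|\gamma'(t)-\gamma'(0)|\leq (e^{1/2}-1)\,|\gamma'(0)|, \qquad\forall t\in\Delta.
\]
As $e^{1/2}-1<1$ and $\gamma'(0)\neq 0$, integration along segments shows that $\gamma$ is injective.

Let $\phi:=u\circ\gamma$. By (\ref{ham}), $g\circ\gamma$ is the non-zero constant $g(q)$. So $\phi$ has no zeros and
\[
F\circ\gamma=\Bigl(\phi,\frac{g(q)}{\phi}\Bigr).
\]
Since $F\circ\gamma$ is injective, $\phi$ is univalent on $\Delta$. By Koebe's one-quarter theorem, $\phi(\Delta)$ contains the disc of centre $\phi(0)$ and radius $\tau|\phi'(0)|/4$. This disc does not contain $0$, so (\ref{ham}) gives
\[
|J_F(q)|=\Bigl|\frac{\phi'(0)}{\phi(0)}\Bigr|\leq\frac{4}{\tau}=\frac{8m}{\delta^2}. \qedhere
\]
\end{proof}

\begin{prop}
\label{product}
Let $P(z,w)=\varphi(zw)$, where $\varphi$ is a non-constant polynomial, and let $Q$ be a polynomial on $\C^2$. If the injective holomorphic map $F=(u,v):\C^2\to\C^2$ satisfies $F^*(e^P\omega)=e^Q\omega$, then $uv$ is a polynomial, and both $J_F$ and $P\circ F-Q$ are constant.
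\end{prop}

\begin{proof}
Set $g:=uv$ and $h:=Q-\varphi\circ g$, so that $J_F=e^h$. Since $|\zeta|\leq C(1+|\varphi(\zeta)|)$ on $\C$, there is an integer $d\geq 0$ such that
\begin{equation}
\label{gh}
M(r,g)\leq C\bigl(r^d+M(r,h)\bigr),\qquad \forall r\geq 1.
\end{equation}
Set $\lambda(r):=1+\log^+M(r,g)$ and $\delta:=1/(4\lambda(r))$. By (\ref{borel}), $\lambda(r+4\delta)\leq 2\lambda(r)$ for most $r$. For these $r$, Lemma \ref{koebe} at the radius $r+\delta$ gives
\[
\log^+M(r+\delta,e^h)\leq\log\frac{8}{\delta^2}+2\lambda(r)\leq C\lambda(r),
\]
and then (\ref{bc}) gives $M(r,h)\leq Cr\lambda(r)^2$. Inserting this in (\ref{gh}) and taking logarithms, we obtain
\[
\lambda(r)\leq C\log r+2\log\lambda(r) \qquad\mbox{for most } r.
\]
Hence $\lambda(r)\leq C\log r$ for most $r$, and $g$ is a polynomial. By Lemma \ref{koebe} with $\delta=1$, $J_F$ is a polynomial too. Having no zeros, it is constant, and so is $h$.
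\end{proof}

\begin{rem}
Injectivity cannot be dropped. If $s:=-we^{-z}$, the map $F=(u,v):=(e^s,ze^{-s})$ has $uv=z$ and $J_F=e^{-z}$, so $F^*(e^{zw}\omega)=\omega$.
\end{rem}

\section{Automorphisms with prescribed Jacobian}

We turn to the existence part of the main theorem. The maps $\Theta$ in the proof below are well known, see e.g.\ \cite{nis84,and90}.

\begin{prop}
\label{exist}
Let $R=z$, or let $R\neq zw$ be of the form (\ref{normal}). Then for every entire function $\psi$ of one variable there is an automorphism of $\C^2$ with Jacobian $e^{\psi\circ R}$.
\end{prop}

\begin{proof}
If $R=z$, take $(z,w)\mapsto(z,e^{\psi(z)}w)$. Otherwise, let $a,b,\ell,p$ be as in (\ref{normal}). The integer
\[
\kappa:=b-a-\ell b
\]
is not zero. Indeed, $\kappa\leq -a$ when $\ell\geq 1$, while for $\ell=0$ the equality $a=b$ would force $R=zw$. Set $\theta:=\psi/\kappa$, $\mu(z,s):=z^as^b$, and
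\[
\Theta(z,s):=\bigl(z\,e^{b\theta(\mu)},\; s\,e^{-a\theta(\mu)}\bigr).
\]
Since $\mu\circ\Theta=\mu$, this is an automorphism, whose inverse is obtained by changing the sign of $\theta$. Moreover,
\[
\Theta^*\Bigl(\frac{dz}{z}\wedge\frac{ds}{s}\Bigr)=\frac{dz}{z}\wedge\frac{ds}{s}+d(\theta\circ\mu)\wedge\frac{d\mu}{\mu}=\frac{dz}{z}\wedge\frac{ds}{s},
\]
so $J_\Theta=e^{(b-a)\theta(\mu)}$. This settles the case $\ell=0$.

Let $\ell\geq 1$. For a polynomial $q$ of degree less than $\ell$, set
\[
\beta_q(z,w):=\bigl(z,\,z^{\ell}w+q(z)\bigr).
\]
This map has Jacobian $z^{\ell}$, and $R=\mu\circ\beta_p$. We shall lift $\Theta$ through $\beta_p$ and a suitable $\beta_q$. Write
\[
(Z,S):=\Theta\circ\beta_p,\qquad \bigl(Z_0(z),S_0(z)\bigr):=\Theta(z,p(z)).
\]
Then $Z=z\,e^{b\theta(R)}$, $Z_0(0)=0$ and $Z_0'(0)\neq 0$. Let $q$ be the Taylor polynomial of order $\ell-1$ of the germ $S_0\circ Z_0^{-1}$ at $0$. The entire functions $Z-Z_0$, $S-S_0$ and $S_0-q(Z_0)$ are divisible by $z^{\ell}$, hence so is $S-q(Z)$. Therefore
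\[
G:=\Bigl(Z,\;\frac{S-q(Z)}{Z^{\ell}}\Bigr)
\]
is an entire map, and
\begin{equation}
\label{lift}
\beta_q\circ G=\Theta\circ\beta_p.
\end{equation}
The same construction, applied to $\Theta^{-1}$ and $q$, gives an entire map $\tilde G$ and a polynomial $\tilde p$ of degree less than $\ell$ such that $\beta_{\tilde p}\circ\tilde G=\Theta^{-1}\circ\beta_q$. Thus $\beta_{\tilde p}\circ\tilde G\circ G=\beta_p$. This identity says that $\tilde G\circ G=(z,W)$, where $W$ is entire and
\[
z^{\ell}W+\tilde p(z)=z^{\ell}w+p(z).
\]
So $z^{\ell}$ divides $\tilde p-p$, whence $\tilde p=p$ and $\tilde G\circ G=\mathrm{id}$. Now $\beta_q\circ G\circ\tilde G=\beta_q$, and in the same way $G\circ\tilde G=\mathrm{id}$. Hence $G$ is an automorphism. Taking Jacobians in (\ref{lift}), we find
\[
Z^{\ell}J_G=e^{(b-a)\theta(R)}z^{\ell},
\]
that is, $J_G=e^{\kappa\theta(R)}=e^{\psi\circ R}$.
\end{proof}

\section{An exotic Fatou--Bieberbach domain}

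In this section $n\geq 2$ is arbitrary.

\paragraph{Unavoidable sets.} The next lemma and the descending induction which follows it are adapted from the construction of unavoidable sets in \cite[Section 4]{rr88}. What we add is that a volume preserving map is forced to avoid the points where the volume form of the target is very small.

\begin{lem}
\label{shell}
Let $0<a<b$ and $k\geq 1$. There is a non-empty finite set $E\subset\partial B_k$, no two points of which are linearly dependent over $\C$, with the following property: if $F:B_b\to B_{k+1}\setminus E$ is holomorphic, $|F(0)|\leq k/2$ and $|J_F(0)|\geq 1$, then $F(B_a)\subset B_k$.
\end{lem}

\begin{proof}
Choose a dense sequence $(x_j)$ of pairwise linearly independent points of $\partial B_k$. Assume that for every $N$ the set $\{x_1,\dots,x_N\}$ fails to have the property, and let $F_N$ be a map which shows this. By Montel's theorem, a subsequence converges locally uniformly on $B_b$ to a map $F$ such that $|F(0)|\leq k/2$, $J_F(0)\neq 0$, and $|F|\geq k$ at some point of $\overline{B}_a$. By the maximum principle, the open set $\{|F|>k\}$ is not empty. The set $\{J_F\neq 0\}$ is connected and dense in $B_b$, so it contains a point $q$ with $|F(q)|=k$. For large $N$ in the subsequence, $F_N(B_b)$ contains a fixed neighbourhood of $F(q)$, and hence a fixed point $x_j$ of the sequence. This is impossible for $N\geq j$.
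\end{proof}

For every integer $k\geq 1$ we set
\[
a_k:=2-2^{-k},\qquad b_k:=\frac{a_k+a_{k+1}}{2},\qquad \epsilon_k:=\bigl(2^{k+2}(k+1)\bigr)^{-n},
\]
and we let $E_k\subset\partial B_k$ be the set which Lemma \ref{shell} associates with $a_k$, $b_k$ and $k$.

\begin{lem}
\label{nomap}
Let $J$ be an entire function such that $|J|<\epsilon_k$ on $E_k$ for every $k$. Then there is no holomorphic map $F:\C^n\to\C^n$ for which $(J\circ F)\,J_F$ is a non-zero constant.
\end{lem}

\begin{proof}
Let $F$ be such a map, fix an integer $k_0\geq\max\{1,2|F(0)|\}$, and set $F_\lambda(z):=F(\lambda z)$. For all large $\lambda>0$ we have
\[
|J_{F_\lambda}(0)|\geq 1,\qquad |J\circ F_\lambda|\,|J_{F_\lambda}|\geq 1.
\]
We claim that for these $\lambda$
\begin{equation}
\label{descend}
F_\lambda(B_{a_k})\subset B_k,\qquad\forall k\geq k_0.
\end{equation}
The inclusion holds for large $k$, because $F_\lambda$ is bounded on $B_2$. Assume that it holds for $k+1$, with $k\geq k_0$. Since $a_{k+1}-b_k=2^{-k-2}$, the Cauchy estimate gives $|J_{F_\lambda}|\leq 1/\epsilon_k$ on $B_{b_k}$. Hence $|J\circ F_\lambda|\geq\epsilon_k$ there, so $F_\lambda(B_{b_k})$ misses $E_k$. Lemma \ref{shell} gives the inclusion for $k$, and the claim follows.

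By (\ref{descend}), $F(B_\lambda)\subset B_{k_0}$ for all large $\lambda$. So $F$ is constant, which contradicts $J_F\neq 0$.
\end{proof}

\paragraph{An infinite composition of triangular maps.} It remains to realize such a function $J$ as the Jacobian of an injective map.

\begin{prop}
\label{fb}
There is an injective holomorphic map $\Psi:\C^n\to\C^n$ such that $|J_\Psi|<\epsilon_k$ on $E_k$ for every $k$.
\end{prop}

\begin{proof}
Enumerate $\bigcup_kE_k$ as $p_1,p_2,\dots$ in such a way that $k_j:=|p_j|$ is non-decreasing. Then $k_j\to\infty$. Let $U_j$ be a unitary map which takes $(k_j,0,\dots,0)$ to $p_j$. Given positive integers $m_j$ and $N_j$, set
\[
S_j(z):=\bigl(z_1,\;e^{-m_j(z_1/k_j)^{N_j}}z_2,\;z_3,\dots,z_n\bigr),\qquad G_j:=U_j\circ S_j\circ U_j^{-1}.
\]
Whatever $N_j$ is, the automorphism $G_j$ fixes $0$ and $p_j$, and
\[
J_{G_j}(0)=1,\qquad J_{G_j}(p_j)=e^{-m_j}.
\]
When $m_j$ is fixed and $N_j\to\infty$, $G_j$ converges to the identity locally uniformly on the open set
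\[
\{z\in\C^n \mid |\langle z,p_j\rangle|<k_j^2\}.
\]
This set contains $B_{k_j}$. It also contains $p_1,\dots,p_{j-1}$, because those among these points which do not lie in $B_{k_j}$ have norm $k_j$ and are not proportional to $p_j$.

Set $\Psi_0:=\mathrm{id}$ and $\Psi_j:=\Psi_{j-1}\circ G_j$. We choose the parameters recursively so that
\begin{equation}
\label{rec}
|J_{\Psi_j}(p_i)|<\frac{\epsilon_{k_i}}{2}\quad\mbox{for } i\leq j,\qquad |\Psi_j-\Psi_{j-1}|<2^{-j}\quad\mbox{on } B_{k_j-1/2}.
\end{equation}
Since $J_{\Psi_j}(p_j)=e^{-m_j}J_{\Psi_{j-1}}(p_j)$, the condition for $i=j$ holds when $m_j$ is large. With $m_j$ fixed, the other conditions hold when $N_j$ is large, by the convergence above and the inductive hypothesis.

By (\ref{rec}), $(\Psi_j)$ converges locally uniformly on $\C^n$ to a map $\Psi$ whose Jacobian satisfies the required bounds. A locally uniform limit of injective holomorphic self-maps of $\C^n$ is injective, unless its Jacobian vanishes identically. Since $J_\Psi(0)=1$, the map $\Psi$ is injective.
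\end{proof}

\section{Proof of the main theorem}

We first recall the structure of polynomials in two variables. A polynomial is {\em primitive} if its generic fibre is irreducible. Every non-constant polynomial on $\C^2$ can be written as $\varphi\circ R$, where $R$ is primitive and $\varphi$ is a polynomial in one variable. The first statement below is due to S.~S.~Abhyankar and T.~T.~Moh \cite{am75} and to M.~Suzuki \cite{suz74}. The second is due to H.~Saito \cite{sai72} and M.~Suzuki \cite{suz77} (see also \cite{bru04}). The third is a special case of Y.~Kawamata's inequality $\bar\kappa(\mbox{total space})\geq\bar\kappa(\mbox{generic fibre})+\bar\kappa(\mbox{base})$ for fibrations by curves \cite{kaw78}.

\begin{thm}
\label{structure}
Let $R$ be a primitive polynomial on $\C^2$, with generic fibre $\Gamma$.
\begin{enumerate}
\item If $\Gamma\cong\C$, then $R=z$ after a polynomial change of coordinates.
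\item If $\Gamma\cong\C^*$, then $R$ has the form (\ref{normal}) after a polynomial change of coordinates in $\C^2$ and an affine one in $\C$.
\item In all other cases $\bar\kappa(\Gamma)=1$, and $\bar\kappa(\C^2\setminus R^{-1}(S))=2$ for every finite set $S\subset\C$ with at least two elements.
\end{enumerate}
\end{thm}

Let $P=\varphi\circ R$ be non-constant. In case (iii), $\C^2\setminus P^{-1}(\varphi(S))$ is a non-empty Zariski open subset of $\C^2\setminus R^{-1}(S)$, so $P$ is of general type. Hence, after a polynomial change of coordinates, every polynomial $P$ on $\C^2$ belongs to one of the following classes:
\begin{itemize}
\item[(A)] $P$ is a polynomial, possibly constant, in $z$ or in some $R\neq zw$ of the form (\ref{normal});
\item[(B)] $P$ is a non-constant polynomial in $zw$;
\item[(C)] $P$ is of general type.
\end{itemize}
A polynomial automorphism $\Phi$ has constant Jacobian, so $\Phi^*(e^P\omega)=e^{P\circ\Phi+c}\omega$ for some $c\in\C$. Each class is stable under the addition of constants. We are therefore free to make polynomial changes of coordinates.

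\begin{proof}[Proof of (i)]
If $P$ is in class (A), then $e^P$ is the Jacobian of an automorphism by Proposition \ref{exist}. Let $P$ be in class (B) or (C), and assume that $e^P=J_G$ for some automorphism $G$. Then $F:=G^{-1}$ satisfies $F^*(e^P\omega)=\omega$. By Proposition \ref{product} or Proposition \ref{general}, with $Q=0$, the function $P\circ F$ is constant. This is impossible, because $P$ is not constant.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $F=(u,v)$ be an automorphism such that $F^*(e^P\omega)=e^Q\omega$. By (i) we may assume that $P$ is in class (B) or (C). In class (C), $F$ itself is polynomial by Proposition \ref{general}.

Let $P$ be in class (B). By Proposition \ref{product}, $J_F$ is constant and $g:=uv$ is a polynomial. Since $F$ is an automorphism, $g$ shares the following properties with $zw$: its generic fibre is $\C^*$, all its fibres are connected, and it has a single critical point, with critical value $0$. Among the polynomials (\ref{normal}), those with $\ell\geq 1$ have a disconnected zero fibre, and those with $\ell=0$ and $ab>1$ have a line of critical points. So Theorem \ref{structure} (ii) gives a polynomial automorphism $\Phi$ such that $g\circ\Phi=zw$.

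The automorphism $H:=F\circ\Phi$ has constant Jacobian and preserves the function $zw$. It fixes the critical point $0$, and $DH(0)$ preserves the quadratic form $zw$. Therefore $J_H=\pm1$. Let $L$ be the identity if $J_H=1$, and $L(z,w):=(w,z)$ otherwise. Then $L^*(e^P\omega)=H^*(e^P\omega)$, so the polynomial automorphism $L\circ\Phi^{-1}$ pulls $e^P\omega$ back to $e^Q\omega$.
\end{proof}

\begin{proof}[Proof of (iii)]
Write $P:=P_n=\ell_0\,\ell_1^2\cdots\ell_n^{n+1}$, where $\ell_0:=1-z_1-\dots-z_n$ and $\ell_j:=z_j$ for $j\geq 1$. The set $\{P\neq0\}$ is the complement in $\PP^n$ of a union $D$ of $n+2$ hyperplanes in general position, and $K_{\PP^n}+D$ is ample. So $tP$ is of general type for every $t\neq 0$.

Let $t\neq 0$ and $s\in\C$, and let $F$ be an automorphism such that $F^*(e^{tP}\omega)=e^{sP}\omega$. We have to show that $F=\mathrm{id}$ and $s=t$. By Proposition \ref{general}, $F$ is polynomial and
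\begin{equation}
\label{ts}
t\,P\circ F=sP+c
\end{equation}
for some $c\in\C$. In particular $s\neq 0$. On $\{P\neq 0\}$ the critical points of $P$ are given by the equations $\ell_j=(j+1)\ell_0$, $1\leq j\leq n$, which have just one solution. The left-hand side of (\ref{ts}) vanishes together with its differential on the infinite set $\{\ell_1\circ F=0\}$. So this set meets $\{P=0\}$, and $c=0$.

The polynomials $\ell_j\circ F$ are irreducible and pairwise non-proportional, because $F$ is a polynomial automorphism. Since the exponents $1,2,\dots,n+1$ are distinct, unique factorization in (\ref{ts}) gives $\ell_j\circ F=c_j\ell_j$ for some constants $c_j$. From $\sum_j\ell_j=1$ we deduce that $\sum_j(c_j-1)\ell_j=0$. The polynomials $\ell_0,\dots,\ell_n$ are linearly independent, so every $c_j$ equals $1$. Hence $F=\mathrm{id}$ and $s=t$.
\end{proof}

\begin{proof}[Proof of (iv)]
Let $\Omega:=\Psi(\C^n)$, with $\Psi$ as in Proposition \ref{fb}. If $H:\C^n\to\Omega$ is holomorphic, then $F:=\Psi^{-1}\circ H$ satisfies $(J_\Psi\circ F)\,J_F=J_H$. By Lemma \ref{nomap}, $J_H$ is not a non-zero constant.
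\end{proof}

A volume form has the {\em volume density property} if the Lie algebra generated by the complete holomorphic vector fields which preserve it is dense, for locally uniform convergence, among all the holomorphic vector fields which preserve it.

\begin{cor}
\label{vdp}
If $P$ is a polynomial on $\C^2$, then $e^P\omega$ has the volume density property if and only if it is standard. For every $n\geq 2$, no non-zero complete holomorphic vector field on $\C^n$ preserves $e^{P_n}\omega$.
\end{cor}

\begin{proof}
The second assertion follows from part (iii) of the main theorem. Standard forms have the volume density property by \cite{and90}. Assume that $e^P\omega$ is not standard, and let $F_t$ be the flow of a complete vector field $X$ which preserves it. By part (i) and Propositions \ref{general} and \ref{product}, $P\circ F_t-P$ is constant for each $t$, so $XP$ is constant. The vector fields $X$ for which $XP$ is constant form a closed Lie algebra. The fields $e^{-P}\partial_z$ and $e^{-P}\partial_w$ preserve $e^P\omega$. Since $P$ is not constant, at least one of the functions $e^{-P}P_z$, $e^{-P}P_w$ is not constant, so one of these fields lies outside that Lie algebra.
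\end{proof}

\section{Concluding remarks}

All the examples above become standard after one stabilization. Indeed, for every entire function $h$ on $\C^n$, the automorphism $(z,\zeta)\mapsto(z,e^{h(z)}\zeta)$ of $\C^{n+1}$ has Jacobian $e^h$. So the pairwise inequivalent manifolds with volume form $(\C^n,e^{tP_n}\omega)$ all have the same product with $(\C,d\zeta)$.

Our classification is confined to dimension two and to finite order. For $n\geq 3$, Proposition \ref{general} rules out the polynomials of general type, but Lemma \ref{koebe} depends on the fibres being curves. For example, we do not know whether $e^{z_1z_2z_3}$ is the Jacobian of an automorphism of $\C^3$. In infinite order, Lemma \ref{nomap} shows that smallness along a discrete set is already an obstruction, so we do not expect a criterion as simple as the one in part (i).

One can also ask which zero-free functions are Jacobians of injective, rather than bijective, holomorphic self-maps of $\C^n$. By Proposition \ref{fb} and Lemma \ref{nomap}, this class is strictly larger than the class of Jacobians of automorphisms. Our obstructions concern entire maps into $(\C^n,e^h\omega)$, and they do not decide whether the larger class contains every zero-free entire function.

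\begin{thebibliography}{Kaw78}

\bibitem[AL92]{al92}
E.~Anders\'en and L.~Lempert, \emph{On the group of holomorphic automorphisms of $\C^n$}, Invent. Math. \textbf{110} (1992), 371--388.

\bibitem[AM75]{am75}
S.~S. Abhyankar and T.~T. Moh, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. \textbf{276} (1975), 148--166.

\bibitem[And90]{and90}
E.~Anders\'en, \emph{Volume-preserving automorphisms of $\C^n$}, Complex Variables Theory Appl. \textbf{14} (1990), 223--235.

\bibitem[Bru04]{bru04}
M.~Brunella, \emph{Complete polynomial vector fields on the complex plane}, Topology \textbf{43} (2004), 433--445.

\bibitem[CG72]{cg72}
J.~Carlson and P.~Griffiths, \emph{A defect relation for equidimensional holomorphic mappings between algebraic varieties}, Ann. of Math. (2) \textbf{95} (1972), 557--584.

\bibitem[FK22]{fk22}
F.~Forstneri\v{c} and F.~Kutzschebauch, \emph{The first thirty years of Anders\'en--Lempert theory}, Anal. Math. \textbf{48} (2022), 489--544.

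\bibitem[For99]{for99}
F.~Forstneri\v{c}, \emph{Interpolation by holomorphic automorphisms and embeddings in $\C^n$}, J. Geom. Anal. \textbf{9} (1999), 93--117.

\bibitem[For18]{for18}
F.~Forstneri\v{c}, \emph{Hyperbolic complex contact structures on $\C^{2n+1}$}, J. Geom. Anal. \textbf{27} (2017), 3166--3175.

\bibitem[GS79]{gs79}
R.~E. Greene and K.~Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. \textbf{255} (1979), 403--414.

\bibitem[Hay64]{hay64}
W.~K. Hayman, \emph{Meromorphic functions}, Clarendon Press, Oxford, 1964.

\bibitem[Iit82]{iit82}
S.~Iitaka, \emph{Algebraic geometry}, Graduate Texts in Mathematics, vol.~76, Springer, New York, 1982.

\bibitem[Kaw78]{kaw78}
Y.~Kawamata, \emph{Addition formula of logarithmic Kodaira dimensions for morphisms of relative dimension one}, Proceedings of the International Symposium on Algebraic Geometry (Kyoto, 1977), Kinokuniya, Tokyo, 1978, pp.~207--217.

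\bibitem[Kut13]{kut14}
F.~Kutzschebauch, \emph{Flexibility properties in complex analysis and affine algebraic geometry}, {\tt arXiv:1309.3070}, 2013.

\bibitem[Mos65]{mos65}
J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem[Nis84]{nis84}
Y.~Nishimura, \emph{Applications holomorphes injectives de $\C^2$ dans lui-m\^eme qui exceptent une droite complexe}, J. Math. Kyoto Univ. \textbf{24} (1984), 755--761.

\bibitem[NW14]{nw14}
J.~Noguchi and J.~Winkelmann, \emph{Nevanlinna theory in several complex variables and Diophantine approximation}, Grundlehren der mathematischen Wissenschaften, vol.~350, Springer, Tokyo, 2014.

\bibitem[RR88]{rr88}
J.-P. Rosay and W.~Rudin, \emph{Holomorphic maps from $\C^n$ to $\C^n$}, Trans. Amer. Math. Soc. \textbf{310} (1988), 47--86.

\bibitem[Sai72]{sai72}
H.~Saito, \emph{Fonctions enti\`eres qui se r\'eduisent \`a certains polyn\^omes (I)}, Osaka J. Math. \textbf{9} (1972), 293--332.

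\bibitem[Sak74]{sak74}
F.~Sakai, \emph{Degeneracy of holomorphic maps with ramification}, Invent. Math. \textbf{26} (1974), 213--229.

\bibitem[Suz74]{suz74}
M.~Suzuki, \emph{Propri\'et\'es topologiques des polyn\^omes de deux variables complexes, et automorphismes alg\'ebriques de l'espace $\C^2$}, J. Math. Soc. Japan \textbf{26} (1974), 241--257.

\bibitem[Suz77]{suz77}
M.~Suzuki, \emph{Sur les op\'erations holomorphes du groupe additif complexe sur l'espace de deux variables complexes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 517--546.

\bibitem[Var01]{var01}
D.~Varolin, \emph{The density property for complex manifolds and geometric structures}, J. Geom. Anal. \textbf{11} (2001), 135--160.

\end{thebibliography}
\end{document}
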